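# Stability conditions for all graded complete intersections, and Toda's Gepner conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Bridgeland stability conditions on the graded singularity category of every weighted homogeneous complete intersection. In particular, the Kuznetsov component of every smooth Fano complete intersection has a stability condition. We also prove Toda's conjecture on Gepner type stability conditions for all weighted homogeneous polynomials.

## 1. Introduction

Give $x_1,\dots,x_n$ positive integer weights $a_j$. Let $f_1,\dots,f_c\in\mathbb C[x]$ be a homogeneous regular sequence of degrees $d_i>0$. Put $R=\mathbb C[x]/(f_1,\dots,f_c)$ and
$$D_{\rm sg}(R)=D^b(\operatorname{gr}R)/\operatorname{Perf}.$$
Suppose the weighted projective stack $X=\{f=0\}$ is smooth and $I=\sum a_j-\sum d_i>0$. Orlov [Or] then identifies $D_{\rm sg}(R)$ with the Kuznetsov component
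$$\operatorname{Ku}(X)=\langle\mathcal O_X,\dots,\mathcal O_X(I-1)\rangle^\perp .$$
For $c=1$, $D_{\rm sg}(R)$ is the category $\operatorname{HMF}^{\rm gr}(f)$ of graded matrix factorizations.

We consider two problems. The first is whether $\operatorname{Ku}(X)$ has a stability condition. The second is Toda's conjecture [To]: if $f$ has degree $d$ and an isolated singularity, then $\operatorname{HMF}^{\rm gr}(f)$ has a stability condition, with a prescribed central charge, that the twist $(1)$ rotates by $2/d$.

**Previous results.** Li [Li] constructed stability conditions on $D^b(X)$ for every smooth projective variety. This does not give them on admissible subcategories.

For hypersurfaces, Toda's conjecture was first proved for ADE singularities (Takahashi, Kajiura–Saito–Takahashi) and in some low-dimensional cases [To]. Wu [Wu] treated Fano hypersurfaces of degrees 3, 4 and 6, and quartic double fivefolds. The strongest result is due to Aravena–Liu–Tevelev [ALT]. They construct Gepner type conditions for all smooth hypersurfaces in ordinary projective space, by restriction from Fermat hypersurfaces.

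For $c\ge2$, the cases of the first problem known to me are intersections of two quadrics, Fano threefolds [BLMS], and intersections of three quadrics [Wu].

**New results.**

**Theorem A.** *For all weights and degrees, and with no assumption on the singularities, $D_{\rm sg}(R)$ admits a stability condition.*

*If $\operatorname{Spec}R$ is smooth away from the origin, this condition is numerical and has the support property on the full numerical Grothendieck group. Its mass $m$ then satisfies $\sum_s\dim\operatorname{Hom}(G,E[s])\le C_G\,m(E)$ for all $G,E$.*

*In particular, this applies to $\operatorname{Ku}(X)$ for every smooth Fano complete intersection $X$.*

**Theorem B (Toda's conjecture).** *Let $f\ne0$ be weighted homogeneous of degree $d>0$, and let $\zeta=e^{2\pi\sqrt{-1}/d}$. Then $\operatorname{HMF}^{\rm gr}(f)$ has a stability condition $(P,Z)$ with $P(\phi)(1)=P(\phi+2/d)$ and*
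$$Z\Big(\bigoplus_j\mathbb C[x](n_{0j})\rightleftarrows\bigoplus_j\mathbb C[x](n_{1j})\Big)=\sum_j\big(\zeta^{n_{0j}}-\zeta^{n_{1j}}\big).$$
*If the singularity is isolated, it has the additional properties in Theorem A.*

**Method.** Our argument resembles the strategy of Kapota–Solomon [KS] for positive Lagrangians. They work with objects whose phases lie in a window, rather than being constant. They modify a representative by surgeries until it reaches a terminal triangle. Positivity makes the central charge bound a volume, which gives finiteness. Comparing rotated hearts then produces objects of constant phase. We adapt their notion of positivity, but use none of their conjectures or results.

Here the surgeries are elementary modifications along coordinate subspaces, as in Langton's theorem. Section 2 turns a "positive" slicing into a stability condition, and is a variant of Bridgeland's deformation theorem [Br, §7]. Section 4 adds variables one at a time. Section 5 adds equations of higher degree. It glues t-structures as Beilinson–Bernstein–Deligne do, and makes a subcategory nearly massless in the spirit of [BPPW].

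## 2. From positive slicings to stability conditions

Write $\mathbf e(\phi)=e^{\pi\sqrt{-1}\phi}$. For slicings we use the notation $P(I)$, $\phi^\pm$ and $d(P,Q)$ of [Br]. Truncation triangles are written $E_{>\theta}\to E\to E_{\le\theta}$.

Stability conditions always have the support property for some homomorphism $v$ from $K_0$ to a lattice of finite rank, through which $Z$ factors. The mass $m(E)$ is the sum of $|Z|$ over the Harder–Narasimhan (HN) factors. It is subadditive in triangles [Ik, Prop. 3.3]. Two stability conditions with the same charge and with slicings at distance $<1$ are equal [Br, Lemma 6.4].

Call a slicing $Q$ **$\epsilon$-positive** for $Z$ if there is $C$ such that every nonzero $E\in Q(\phi)$ satisfies
$$Z(E)\in\mathbb R_{>0}\,\mathbf e([\phi-\epsilon,\phi+\epsilon]),\qquad \|v(E)\|\le C|Z(E)|.$$
Let $I$ be an interval of length $<1-2\epsilon$ with midpoint $\theta$. The additive function $\operatorname{vol}=\operatorname{Re}(\mathbf e(-\theta)Z)$ then satisfies
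$$\operatorname{vol}(E)\ge c_I\max(1,\|v(E)\|)\quad\text{for }0\ne E\in Q(I),\tag{1}$$
with $c_I>0$.

**Theorem 2.1.** *If $Q$ is $\epsilon$-positive for $Z$ and $0\le\epsilon<1/4$, there is a stability condition $(P,Z)$ with $d(P,Q)\le\epsilon$. The $Q$-factors $E_j$ of a $P$-semistable object $E$ satisfy*
$$\textstyle\sum_j|Z(E_j)|\le |Z(E)|/\cos 2\pi\epsilon.\tag{2}$$

*Proof.* Put $\ell_\theta=\operatorname{Im}(\mathbf e(-\theta)Z)$ and $M_\theta=Q([\theta-\epsilon,\theta+\epsilon])$. Subobjects and quotients in $M_\theta$ refer to triangles with all three terms in $M_\theta$. Define:

- $\mathcal T_\theta\subset M_\theta$: the objects all of whose nonzero quotients have $\ell_\theta>0$;
- $\mathcal F_\theta\subset M_\theta$: the objects all of whose subobjects have $\ell_\theta\le0$.

By (1), the subobjects of $E\in M_\theta$ have finitely many classes. Choose a subobject $T$ maximizing $\ell_\theta$, and of least volume among these. Then $T\in\mathcal T_\theta$ and $E/T\in\mathcal F_\theta$. So every object of the category lies in $D^{>\theta}*D^{\le\theta}$, where $*$ denotes extensions and
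$$D^{>\theta}=Q(>\theta+\epsilon)*\mathcal T_\theta,\qquad D^{\le\theta}=\mathcal F_\theta*Q(<\theta-\epsilon).$$

We claim that $\operatorname{Hom}(D^{>\theta'},D^{\le\theta})=0$ for $\theta\le\theta'\le\theta+1/4$. Only a map $T\to F$ with $T\in\mathcal T_{\theta'}$ and $F\in\mathcal F_\theta$ needs attention. Suppose its image $J$ in the heart $Q((\theta-\frac12,\theta+\frac12])$ is nonzero. Then $J\in Q([\theta'-\epsilon,\theta+\epsilon])$.

Let $K$ be the kernel and $K_1=K_{\ge\theta'-\epsilon}$. Then $T/K_1$ is a nonzero quotient of $T$ in $M_{\theta'}$, and $\ell_{\theta'}(K/K_1)\le0$ by positivity. Hence $\ell_{\theta'}(J)>0$.

Dually, the preimage in $F$ of $(F/J)_{>\theta+\epsilon}$ is a subobject in $M_\theta$, and $\ell_\theta((F/J)_{>\theta+\epsilon})\ge0$. Hence $\ell_\theta(J)\le0$.

The phase of $Z(J)$ lies in $[\theta'-2\epsilon,\theta+2\epsilon]$. It is therefore both $>\theta'$ and $\le\theta$. This contradiction proves the claim.

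Since $D^{>\theta}[1]\subset Q(>\theta+\epsilon)$ and $D^{\le\theta}[-1]\subset Q(<\theta-\epsilon)$, we have a nested family of t-structures. Define
$$P(\phi)=\bigcap_{\delta>0}\big(D^{>\phi-\delta}\cap D^{\le\phi+\delta}\big)\subset M_\phi .$$
Nonzero objects of $P(\phi)$ have $\ell_{\phi-\delta}\ge0\ge\ell_{\phi+\delta}$ for small $\delta$. So their charge has phase $\phi$.

For HN filtrations, cut an object at finitely many values of $\theta$ spaced less than $1-4\epsilon$ apart. Then (1) applies to each piece and all its further truncations. A piece lying in no $P(\phi)$ has two nonzero truncations at some $\theta$. By (1), this splitting can be repeated only finitely often. Merging factors of equal phase gives the filtration.

Finally, for $E\in P(\phi)$ the phase of each $Z(E_j)$ is within $2\epsilon$ of $\phi$. This gives (2) and the support property. ∎

**Lemma 2.2 (termination).** *Fix a stability condition and $0\le b-a<1$. Given triangles $X_{k+1}\to X_k\to L_k$ with $X_k\in P(\ge a)$ and $L_k\in P([a,b])$, only finitely many $L_k$ are nonzero.*

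*Proof.* The cone $M_k$ of $X_k\to X_0$ lies in $P([a,b])$. So $X_0\to M_k$ factors through $(X_0)_{\le b}$. The fibre $Y_k$ of $(X_0)_{\le b}\to M_k$ lies in $P(\le b)$. The triangle $(X_0)_{>b}\to X_k\to Y_k$ shows that $Y_k\in P(\ge a)$. Thus $\sum_{j<k}\operatorname{vol}(L_j)\le\operatorname{vol}((X_0)_{\le b})$. Now apply (1). ∎

## 3. Factorization categories

Bigrade $\mathbb C[x,p_1,\dots,p_c]$ by (weight, cohomological degree), with $x_j$ in bidegree $(a_j,0)$ and $p_i$ in bidegree $(-d_i,2)$. Put $W=\sum p_if_i$.

For a smooth invariant locally closed subvariety $V$ of its spectrum, let $\operatorname{MF}(V)$ be the absolute derived category of bigraded coherent sheaves with an endomorphism $\partial$ of bidegree $(0,1)$ satisfying $\partial^2=W$. The functors $(1)$ and $[1]$ shift the two gradings.

Let $d=\max d_i$. Call $p_i$ *top* if $d_i=d$, and let $q$ be the number of top coordinates. Put
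$$Y=\{p\ne0\},\quad Y_0=Y\cap\{x=0\},\quad S=Y\cap\{\text{all top }p_i=0\},\quad U=Y\setminus S.$$

We use the following standard facts. For the formalism in (F1)–(F3), see [EP, BFK, Hi, Sh].

**(F1)** Every object has a locally free representative. Morphisms between these are computed by the hypercohomology of the weight-zero part of the Hom complex.

**(F2)** Let $i$ be the inclusion of the zero divisor of a coordinate of bidegree $(a,b)$, and put $\nu=(-a)[-b]$. There are adjunctions $i^*\dashv i_*\dashv i^!=\nu^{-1}i^*[-1]$, and triangles
$$\nu E\to E\to i_*i^*E,\qquad \nu B[1]\to i^*i_*B\to B,\qquad B\to i^!i_*B\to\nu^{-1}B[-1].$$

**(F3)** $\operatorname{MF}(U)$ is the Verdier quotient of $\operatorname{MF}(Y)$ by the thick subcategory generated by pushforwards from $S$.

**(F4)** $D_{\rm sg}(R)\simeq\operatorname{MF}(Y)$ [Is, Sh, Hi]. Twists of the residue field correspond, up to shift, to twists of $\mathcal O_{Y_0}$. For $c=1$, setting $p_1=1$ identifies $\operatorname{MF}(Y)$ with $\operatorname{HMF}^{\rm gr}(f)$.

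**(F5)** The dg category $\operatorname{MF}(U)$ is homologically smooth [BFK; FK, §2]. The hypotheses there are that the quotient of $U$ by the weight action has finite diagonal and that $\operatorname{Crit}W\subset W^{-1}(0)$. The first holds because some top $p_i$ is nonzero at each point. The second holds because $W=\sum p_i\,\partial W/\partial p_i$.

### Degrees

Define the *degree* of an element of bidegree $(a,b)$ to be $2a/d+b$. Top coordinates have degree $0$, and all other coordinates have positive degree. Setting the latter to zero one at a time gives a chain of divisors
$$\mathbb C^q\setminus0=U_0\subset U_1\subset\dots\subset U.$$
Each $U_l$ projects to $\mathbb P^{q-1}$.

For $E\in\operatorname{MF}(U_l)$, take its derived restrictions to the fibres of $U_0\to\mathbb P^{q-1}$. Let $\deg E$ be the finite set of degrees in which one of these restrictions has cohomology. Restriction to $U_{l-1}$ does not change $\deg E$.

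**Lemma 3.1.**

1. *If every element of $\deg E$ is less than every element of $\deg F$, then $\operatorname{Hom}(E,F)=0$. In particular, $\deg E=\emptyset$ implies $E=0$.*
2. *If $\deg E$ misses $(s,s+1]$, there is a triangle $E'\to E\to F$ with $\deg E'\le s<\deg F$. Such a triangle is unique.*

*Proof.* Take locally free representatives and work near $z\in\mathbb P^{q-1}$. Each unit entry of $\partial$ splits off a contractible summand with basis $e,\partial e$. What remains is free, and the degrees of its generators are those of the cohomology at $z$.

(1) In weight zero, degree equals cohomological degree. So the Hom complex is locally homotopy equivalent to a complex in positive degrees, and its zeroth hypercohomology vanishes.

(2) Let $E'$ be generated by the homogeneous local sections of degree $\le s$ and their images under $\partial$. This construction commutes with direct sums. On a summand $\langle e,\partial e\rangle$ it gives everything or zero. On the remaining summand it gives the span of the generators of degree $\le s$, because $\partial$ has degree $1$. So $E'$ and $E/E'$ are locally free with the required degrees. Uniqueness follows from (1). ∎

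### The starting point

Regrading gives
$$\operatorname{MF}(U_0)=\bigoplus_{a=0}^{d-1}D^b(\mathbb P^{q-1})(a),\qquad E(d)=E\otimes\mathcal O_{\mathbb P}(-1)[2].$$
Let $\zeta=\mathbf e(2/d)$. Call a sequence of stability conditions $(P_t,Z_t)_{t\gg0}$ on $\operatorname{MF}(U_l)$, with class map $v(E)=[E|_{U_0}]$, **good** if it satisfies the following.

**(G1)** For each $a\in\mathbb Z$ there are $\eta_t\to0$ such that every $E\in P_t(\phi)$ satisfies
$$E(a)\in P_t\big([\phi+\tfrac{2a}d-\eta_t,\ \phi+\tfrac{2a}d+\eta_t]\big),\qquad |Z_t(E(a))-\zeta^aZ_t(E)|\le\eta_t|Z_t(E)|.$$

**(G2)** For each $t$, the functions $\phi^+(E)+\min\deg E$ and $\phi^-(E)+\max\deg E$ are bounded on nonzero objects.

**(G3)** For each $t$ and $G$, there is $C$ with $\dim\operatorname{Hom}(G,E)\le C\,m(E)$ for all $E\in P_t((0,1])$.

By shifting $G$, (G3) extends to any bounded interval of phases.

**Lemma 3.2.** *$\operatorname{MF}(U_0)$ has a good sequence. If $q=1$, it can be taken constant, with all $\eta_t=0$.*

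*Proof.* For $q=1$ the category is semisimple. Give $\mathcal O(a)$ phase $2a/d$ and charge $\zeta^a$.

For $q>1$ we use Li's construction [Li, §§5–6]. Let $\Gamma$ be an elliptic curve and $H$ the product polarization of $\Gamma^{q-1}$. Let $\pi:\Gamma^{q-1}\to\mathbb P^{q-1}$ be the quotient by signed permutations, so that $\pi^*\mathcal O(1)\equiv2H$. For rational $\alpha>0$ and $b$ there are stability conditions $\sigma^{\alpha,b}$ on $\Gamma^{q-1}$ with these properties:

- tensoring by $H$ replaces $b$ by $b+1$, and $\sigma^{1,b}\to\sigma^{1,0}$ as $b\to0$;
- $\sigma^{t^2\alpha,t^2b}$ is induced from $\sigma^{\alpha,b}$ through pushforward by the isogeny $[t]$;
- $\sigma^{\alpha,b}$ induces a stability condition on $\mathbb P^{q-1}$ through $\pi^*$.

Here "induced through $\Phi$" means that the semistability, phase and charge of $E$ are those of $\Phi E$. The resulting conditions on $\mathbb P^{q-1}$ satisfy (G3) by [L+, Thm. 7.5].

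Let $\sigma_t$ be induced from $\sigma^{1,0}$ through $[t]_*\pi^*$. Its twist by $\mathcal O(k)$ is induced through the same functor from $\sigma^{1,2k/t^2}$. So the distance between the two slicings tends to $0$. By the support property of $\sigma^{1,0}$, the ratio of the two charges tends to $1$ uniformly on semistable objects.

Put $\sigma_t$, rotated by $2a/d$, on the $a$-th summand. This gives (G1). By Beilinson's resolution, all coherent sheaves have phases in one bounded interval. Taking orthogonals shows that the t-structure of $\sigma_t$ is at bounded distance from the standard one. Cohomological amplitude and Tor-amplitude differ by at most $q-1$, so (G2) follows. ∎

## 4. Adding a variable

**Proposition 4.1.** *Let $i:U_{l-1}\to U_l$ be the inclusion. A good sequence $(P_t,Z_t)$ on $\operatorname{MF}(U_{l-1})$ gives a good sequence $(\tilde P_t,Z_t\circ i^*)$ on $\operatorname{MF}(U_l)$. If (G1) holds with all $\eta_t=0$, this remains true.*

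*Proof.* Let $r>0$ be the degree of the new coordinate, and let $\nu$ be as in (F2). Fix a large $t$ and omit it from the notation. By (G1), $\nu^{\pm1}$ shifts phases by $\mp r$ with error at most $\eta$, where $\eta$ is as small as we like. Put
$$w=\max(0,1-r+\eta)<1.$$
The functor $i^*$ is conservative by Lemma 3.1. Define
$$Q(\phi)=\{E:\ i^*E\in P(\ge\phi),\ \operatorname{Hom}(G,E)=0\text{ whenever }i^*G\in P(>\phi)\}.$$

**Step 1: the terminal triangle.** Suppose $i^*E\in P(\ge\phi)$. We construct a triangle
$$E'\to E\to E'',\qquad i^*E'\in P(>\phi),\quad E''\in Q(\phi),\quad i^*E''\in P([\phi,\phi+w]).\tag{3}$$

Start with $E_0=E$. Let $A_k=(i^*E_k)_{>\phi}$ and $B_k=(i^*E_k)_{\le\phi}$. Define $E_{k+1}$ as the fibre of the adjoint map $E_k\to i_*B_k$. By (F2) and the octahedral axiom there is a triangle
$$i^*E_{k+1}\to A_k\to\nu B_k[1].$$
Let $L_k$ be the cone of the composite $A_{k+1}\to i^*E_{k+1}\to A_k$. A second octahedron gives
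$$B_{k+1}\to L_k\to\nu B_k[1].\tag{4}$$
The definition of $L_k$ gives $L_k\in P(>\phi)$, and (4) gives $L_k\in P(\le\phi+w)$. By Lemma 2.2, $L_k=0$ for large $k$. From then on, $A_{k+1}\cong A_k$ and $B_{k+1}\cong\nu B_k$.

By (G2), choose $s$ bounding above the degrees of all objects of $P(>\phi)$. Since $\nu$ adds $r$ to degrees, $\deg B_k>s+1$ for large $k$. Lemma 3.1 then gives a triangle $E'\to E_k\to F$ with $\deg E'\le s<\deg F$. By uniqueness, its restriction is $A_k\to i^*E_k\to B_k$.

Let $E''$ be the cone of $E'\to E$. It is an extension of $F$ and the objects $i_*B_j$, $j<k$. So it receives no maps from any $G$ with $i^*G\in P(>\phi)$. Also, $i^*E''$ is an extension of the $L_j$ and of $B_0\in P(\phi)$. This proves (3).

We record two consequences. First, $\phi^+(i^*E')\le\phi^+(i^*E)$, because $L_j[-1]\in P(<\phi)$. Second, if $E\in Q(\phi)$, then $E'\to E$ is zero. So $E'[1]$ is a summand of $E''$, which forces $E'=0$.

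**Step 2: $Q$ is a slicing.** The shift and Hom-vanishing axioms hold by definition. Given $E\ne0$, apply (3) with $\phi=\phi^-(i^*E)$, and repeat with $E'$.

The successive phases increase strictly and are bounded by $\phi^+(i^*E)$. If the process were infinite, the restrictions of all late factors would lie in one interval of length $<1$. This contradicts Lemma 2.2. Hence $Q$ is a slicing, and
$$\phi_Q^-(E)=\phi^-(i^*E),\qquad \phi^+_Q(E)\le\phi^+(i^*E)\le\phi_Q^+(E)+w.\tag{5}$$

**Step 3: positivity.** We claim there is $\beta<1/2$, independent of large $t$, such that $Z(i^*E)$ has phase in $[\phi,\phi+\beta]$ for all nonzero $E\in Q(\phi)$.

If $r\ge1$, then $w\le\eta$ and we take $\beta=1/4$. If $r<1$, fix
$$(1-r)/2<\beta<\min(1/2,\,1-r).$$
Rotate so that $\phi=0$, and put $\ell=\operatorname{Im}(\mathbf e(-\beta)Z)$. Run Step 1 on $E$, and set $B_{-1}=0$ and $L_{-1}=B_0$. Then (4) holds for $k\ge-1$, and $[i^*E]=\sum_{k\ge-1}[L_k]$. Put
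$$H_k=\ell\big((\nu B_k[1])_{>\beta}\big)\ge0.$$
It suffices to prove
$$\ell(L_k)\le H_k-H_{k+1}.\tag{6}$$
Indeed, $H_{-1}=0$, so summing gives $\ell(i^*E)\le0$. The phase of $Z(i^*E)$ is already known to lie in $[0,w]$, so it lies in $[0,\beta]$.

Let $K\to B_{k+1}\to K'$ be the triangle that $\nu[1]$ carries to the truncation triangle of $\nu B_{k+1}[1]$ at $\beta$. The phases of $K'$ are at most $\beta-1+r+\eta<0$. Those of $K$ exceed $\beta-1$. They are at most $0$, since $K$ is an extension of $K'[-1]$ and $B_{k+1}$.

Let $M$ be the cone of $K\to L_k$. Then $M\in P(\ge0)$, and (4) gives a triangle $K'\to M\to\nu B_k[1]$. Taking cohomology in the heart $P((\beta,\beta+1])$ shows that $M_{>\beta}$ embeds in $(\nu B_k[1])_{>\beta}$. Since $\ell\ge0$ on this heart,
$$\ell(M)\le\ell(M_{>\beta})\le H_k.$$

For each HN factor $N$ of $K$, (G1) gives $Z(N)-Z(\nu N)=zZ(N)$, where $z$ is within $\eta$ of
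$$1-\mathbf e(-r)=2\sin(\pi r/2)\,\mathbf e((1-r)/2).$$
For small $\eta$, the phase of $z$ lies in $[0,\beta]$. The phase of $N$ lies in $(\beta-1,0]$. Hence $\ell(N)-\ell(\nu N)\le0$. Summing over the factors gives $\ell(K)+H_{k+1}\le0$. Since $\ell(L_k)=\ell(K)+\ell(M)$, this proves (6).

**Step 4: conclusion.** For $E\in Q(\phi)$ we have $m(i^*E)\le|Z(i^*E)|/\cos(\pi w/2)$. Together with Step 3, this shows that the slicing $\phi\mapsto Q(\phi-\beta/2)$ is $\beta/2$-positive for $\tilde Z=Z\circ i^*$. Theorem 2.1 gives a stability condition $(\tilde P,\tilde Z)$. By (2) and subadditivity of mass,
$$m(i^*E)\le C_0\,\tilde m(E)\quad\text{for all }E,\tag{7}$$
with $C_0$ independent of large $t$.

Property (G2) follows from (5).

For (G3), fix $G$ and let $E\in\tilde P((0,1])$. By (G2) and Lemma 3.1, $\operatorname{Hom}(G,\nu^{k_0}E)=0$ for some $k_0$ independent of $E$. The first triangle of (F2) gives
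$$\dim\operatorname{Hom}(G,E)\le\sum_{0\le k<k_0}\dim\operatorname{Hom}(\nu^{-k}i^*G,i^*E).$$
Now use (5), (7), and (G3) on $U_{l-1}$.

For (G1), fix $a$ and let $\eta$ be its error on $U_{l-1}$. By (7), the charge inequality holds with error $C_0\eta$. Consider the stability condition
$$P'(\phi)=\tilde P(\phi+2a/d)(-a),\qquad Z'(E)=\zeta^{-a}\tilde Z(E(a)).$$
By the equality in (5), the same operation moves $Q$ by at most $\eta$. So $d(P',\tilde P)\le\beta+\eta$.

Theorem 2.1, applied to $\tilde P$ and $Z'$, gives a stability condition with charge $Z'$ within $\arcsin(C_0\eta)/\pi$ of $\tilde P$. It is at distance $<1$ from $P'$, so it equals $(P',Z')$. Thus $d(P',\tilde P)\le\arcsin(C_0\eta)/\pi$. This proves (G1), including the case $\eta=0$. ∎

**Proof of Theorem B.** Here $c=q=1$ and $Y=U$. Apply Lemma 3.2, and then Proposition 4.1 once for each variable. The resulting charge is that of the restriction to $x=0$, which is the stated one. The rotation property is (G1) with $\eta=0$. The additional properties for isolated singularities are proved in Section 6. ∎

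We need one more consequence of (G3).

**Lemma 4.2.** *Fix a member of a good sequence on $\operatorname{MF}(U)$. There are a finite set $\mathcal G$ of objects and constants $e,C$ with the following property. Every $A\in P((0,1])$ is a retract of an object with an $e$-step filtration, each factor of which is a direct sum of at most $C\,m(A)$ objects of $\mathcal G$.*

*Proof.* This is a ghost-lemma argument. By (F5), there is an object $G$ such that, on the derived category of dg modules, the identity functor is a retract of an $e$-fold extension of shifts of $\operatorname{RHom}(G,-)\otimes G$.

For $s\gg0$ we have $\operatorname{Hom}(A,G[-s])=0$, uniformly in $A$. So there is $s_0$ such that any map vanishing on $\operatorname{Hom}(G[-s],-)$ for all $s\le s_0$ also vanishes after applying any of the $e$ factors followed by $\operatorname{Hom}(A,-)$. By the long exact sequences, a composite of $e$ such maps vanishes on $\operatorname{Hom}(A,-)$.

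Put $X_0=A$, and let $X_{k+1}$ be the cone of the evaluation map
$$V_k=\bigoplus_{s\le s_0}\operatorname{Hom}(G[-s],X_k)\otimes G[-s]\longrightarrow X_k.$$
By induction on $k$ and (G3), these Hom spaces vanish for $s$ below a bound independent of $A$, and each has dimension $O(m(A))$. The composite $A\to X_e$ is zero. So $A$ is a retract of its fibre, which is filtered by $V_0,\dots,V_{e-1}$. ∎

## 5. Adding equations of higher degree

For $E\in\operatorname{MF}(Y)$, let $h_a(E)$ and $\chi_a(E)$ be the total dimension and the Euler characteristic of
$$\bigoplus_s\operatorname{Hom}(\mathcal O_{Y_0},E|_{Y_0}(a)[s]).$$
These are finite, since $Y_0$ modulo the weight action is a weighted projective stack. The Koszul complex of $p_1,\dots,p_c$ shows that every $\chi_a$ is an integer combination of $\chi_0,\dots,\chi_{\sum d_i-1}$. In this section these functions form the class map $v$.

**Proposition 5.1.** *For each $\rho<2/d$, $\operatorname{MF}(Y)$ has a stability condition such that:*

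*(a) $Z$ is a linear combination of the $\chi_a$;*

*(b) $h_a(E)\le C_a\,m(E)$ for all $a$ and $E$;*

*(c) $P(\ge\theta)(1)\subset P(\ge\theta+\rho)$ for all $\theta$.*

*Proof.* We induct on the number of distinct degrees. Write $i:S\to Y$ and $j:U\to Y$ for the inclusions, and $D=\operatorname{MF}(Y)$.

The space $S$ is the space $Y$ for the equations of degree $<d$. By induction it has a stability condition $(P_S,Z_S)$ satisfying (a)–(c) for some $\rho'>2/d$. If $S$ is empty, read $\operatorname{MF}(S)=0$ throughout.

The conormal twist of a top coordinate is $\nu=(d)[-2]$. It therefore *raises* phases on $S$ by at least $\kappa=d\rho'-2>0$. Applying (F2) $q$ times gives:

$(*)$ The fibre of $i^*i_*B\to B$ is an extension of objects $\nu^kB[k]$ with $k\ge1$. The cone of $B\to i^!i_*B$ is an extension of objects $\nu^{-k}B[-k]$ with $k\ge1$.

On $U$, choose a member $(P_U,Z_U)$ of a good sequence whose error $\eta$ for $a=1$ is less than $2/d-\rho$.

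The charge $Z_Uj^*$ is a linear combination of the $\chi_a$. Indeed, it is a combination of the functions $\chi(\mathcal O_{U_0},E|_{U_0}(a))$, and $U_0\subset Y_0$ has a Koszul resolution. Base change shows that $i_*$ preserves $h_a$ and $\chi_a$. So $Z_S=Z'i_*$ for some linear combination $Z'$ of the $\chi_a$.

**Step 1: objects supported on $S$.** Let $N\subset D$ be the triangulated subcategory generated by $i_*\operatorname{MF}(S)$. We claim that $N(\phi)=i_*P_S(\phi)$ is a slicing of $N$.

By $(*)$, the map $\operatorname{Hom}(A,B)\to\operatorname{Hom}(i_*A,i_*B)$ is bijective when $\phi^+(B)<\phi^-(A)+1+\kappa$. This gives Hom-vanishing. It also shows that an extension $i_*B\to E\to i_*A$ comes from $S$ whenever $\phi^+(B)<\phi^-(A)+\kappa$.

Filter an object of $N$ by pushforwards, and cut each factor at $\theta$. If a factor of phases $<\theta$ immediately precedes one of phases $\ge\theta$, their extension comes from $S$. Truncating it there reverses their order without enlarging the range of phases. Finitely many such exchanges sort the filtration at $\theta$.

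Sort at finitely many values spaced less than $\kappa$ apart. Each resulting block comes from $S$, and so has an HN filtration. This proves the claim.

Thus $N$ has a stability condition with charge $Z'$, satisfying (b). We write $m$ for its mass. Since $N$ has a bounded t-structure, it is idempotent complete [LC], hence thick. By (F3), $D/N=\operatorname{MF}(U)$.

**Step 2: terminal modifications.** For every $E\in D$ and $\theta$ there are triangles
$$E'\to E\to L_\theta E,\qquad L_\theta E\in N(<\theta),\quad \operatorname{Hom}(E',N(<\theta))=0,\tag{8}$$
$$T\to E\to E'',\qquad T\in N(\ge\theta),\quad\operatorname{Hom}(N(\ge\theta),E'')=0.\tag{9}$$

For (8), replace $E$ by the fibre of $E\to i_*B$, where $B=(i^*E)_{<\theta}$. By $(*)$, the new restriction is an extension of $(i^*E)_{\ge\theta}$ and objects $\nu^kB[k-1]$. So its lowest phase is at least $\min(\theta,\phi^-(i^*E)+\kappa)$. After finitely many steps the restriction lies in $P_S(\ge\theta)$, which is the required orthogonality.

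The proof of (9) is dual, using $i^!$. Both statements also hold with $(\le,>)$ in place of $(<,\ge)$. Note that $L_\theta$ is left adjoint to the inclusion $N(<\theta)\subset D$.

We also need the following.

$(**)$ *Suppose $\operatorname{Hom}(E,N(<\theta))=0$. Then $j^*$ is injective on $\operatorname{Hom}(E,F)$ if $\operatorname{Hom}(N(\ge\theta),F)=0$. It is bijective if $\operatorname{Hom}(N(\ge\theta-1),F)=0$.*

A map killed by $j^*$ factors through some $T\in N$, hence through $T_{\ge\theta}$, and so vanishes. For surjectivity, represent a map by a roof $E\to F'\leftarrow F$, where $F\to F'$ has cone $T\in N$. The map $T\to F[1]$ factors through $T_{<\theta}$, so we may assume $T\in N(<\theta)$. Then $E\to F'$ lifts to $F$.

**Step 3: the glued slicing.** Define
$$D_{\ge\theta}=\{E: j^*E\in P_U(\ge\theta),\ \operatorname{Hom}(E,N(<\theta))=0\},$$
$$D_{<\theta}=\{E: j^*E\in P_U(<\theta),\ \operatorname{Hom}(N(\ge\theta),E)=0\}.$$
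These are orthogonal by $(**)$.

Given $E$, lift $j^*E\to(j^*E)_{<\theta}$ to a map $E\to F$ in $D$. By (9) we may take $F\in D_{<\theta}$. Applying (8) to its fibre gives $E'\in D_{\ge\theta}$. The cone of $E'\to E$ is an extension of $F$ and an object of $N(<\theta)$, so it lies in $D_{<\theta}$. Thus we have a t-structure. In the same way we get a t-structure $(D_{>\theta},D_{\le\theta})$.

Put $Q(\phi)=D_{\ge\phi}\cap D_{\le\phi}$. Cut $E$ with both t-structures at each HN phase of $j^*E$. Each piece lies either in some $Q(\phi)$, or in $N$ with phases in the gap between cuts. Refining the latter pieces by Step 1 shows that $Q$ is a slicing.

**Step 4: a linear bound.** Let $E\in Q(\phi)$ with $0<\phi\le1$, and put $u=|Z_U(j^*E)|$. Implied constants below are independent of $E$ and $\phi$. Take the triangle (9) at $\theta=\phi-1$, and write it as
$$T\to E\to J.$$
Since $E\in Q(\phi)$, we have $T\in N([\phi-1,\phi])$ and
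$$\operatorname{Hom}(J,N(<\phi))=0=\operatorname{Hom}(N(\ge\phi-1),J).\tag{10}$$
Put $\mu(G)=m(L_2G)$. For $\theta\le2$ we have $L_\theta G=(L_2G)_{<\theta}$, so $m(L_\theta G)\le\mu(G)$. We claim
$$h_a(J)=O(u),\qquad\mu(J)=O(u).\tag{11}$$

Both functions are additive on direct sums, and $h_a$ is subadditive in triangles. For a map $G\to G'$, the $3\times3$ lemma shows that $L_2$ of its cone is a truncation of the cone of $L_2G\to L_2G'$. Hence a triangle $G_1\to G_2\to G_3$ gives
$$\mu(G_2)\le\mu(G_1)+\mu(G_3[-1]).\tag{12}$$

By Lemma 4.2, $j^*E$ is a retract of an object $A$ obtained from $0$ by taking, $e$ times, the fibre of a map to some $V[1]$. Each $V$ is a sum of $O(u)$ objects of $\mathcal G$. We lift this construction to $D$.

Suppose the object lifted so far is an extension of objects from a fixed finite set. Then it has no maps to $N(<\theta)$, for some fixed $\theta\le0$. By (9), choose lifts of the objects of $\mathcal G$ that receive no maps from $N(\ge\theta-2)$. By $(**)$, the next map lifts. These choices of lifts do not depend on $E$.

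We obtain $\tilde A$ with $j^*\tilde A=A$ and $\operatorname{Hom}(N(\ge-2),\tilde A)=0$. It is an extension of $O(u)$ objects from a fixed finite set. By (12), $\mu(\tilde A)$ and $\mu(\tilde A[-1])$ are $O(u)$. So is $h_a(\tilde A)$.

Let $J_0$ be the fibre of $\tilde A\to L_\phi\tilde A$. Since $m(L_\phi\tilde A)=O(u)$, (12) and (b) on $N$ show that $J_0$ satisfies (11). It also satisfies (10). By $(**)$, the retraction of $j^*J_0=A$ onto $j^*J=j^*E$ lifts to $D$. So $J$ is a retract of $J_0$, and (11) follows.

**Step 5: $T$ is nearly semistable.** We show that
$$\mathbf e(-\phi)Z'(T)=m(T)+O(u).\tag{13}$$
Put $B=T_{<\phi}$ and $L=L_\phi(J[-1])=(L_{\phi+1}J)[-1]$. Both lie in the heart $\mathcal H=N([\phi-1,\phi))$, the latter by (10). By (11), $m(L)=O(u)$.

For $G\in\mathcal H$ we have $\operatorname{Hom}(E,G)=0$. Hence
$$\operatorname{Hom}(B,G)=\operatorname{Hom}(T,G)\hookrightarrow\operatorname{Hom}(J[-1],G)=\operatorname{Hom}(L,G).$$
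So $B$ is a quotient of $L$ in $\mathcal H$.

Let the HN factors of $B$ have masses $m_k$ and phases $\phi-\delta_k$, with $0<\delta_k\le1$. The function $-\operatorname{Im}(\mathbf e(-\phi)Z')$ is nonnegative on $\mathcal H$. Therefore
$$\sum m_k\sin\pi\delta_k\le m(L).$$
Next, $B_{\le\phi-1/2}$ is a quotient of $L_{\le\phi-1/2}$. The kernel has phases in $[\phi-1,\phi-\frac12]$, where $-\operatorname{Re}(\mathbf e(-\phi)Z')\ge0$. Therefore
$$\sum m_k\max(0,-\cos\pi\delta_k)\le m(L).$$
For $0\le\delta\le1$ we have $|\mathbf e(-\delta)-1|\le2\sin\pi\delta+2\max(0,-\cos\pi\delta)$. So the error in (13) is at most $4m(L)$.

**Step 6: conclusion.** For $\lambda>0$, put $Z=Z_Uj^*+\lambda Z'$. By (11), $Z'(J)=O(u)$. With (13) this gives
$$\mathbf e(-\phi)Z(E)=u+\lambda\,m(T)+O(\lambda u),\qquad h_a(E)=O(u+m(T)),$$
with constants independent of $\lambda$. If $u=0$, then $J=0$ and $E=T$.

For small $\lambda$, the slicing $Q$ is therefore $\epsilon$-positive for $Z$, with $\epsilon=O(\lambda)$. Theorem 2.1 gives a stability condition $(P,Z)$. It satisfies (a) by construction, and (b) by (2).

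Finally, $D_{\ge\theta}$ is defined by the conditions $j^*E\in P_U(\ge\theta)$ and $i^*E\in P_S(\ge\theta)$. So $(1)$ maps it into $D_{\ge\theta+2/d-\eta}$. Property (c) follows once $2\epsilon<2/d-\eta-\rho$. ∎

## 6. End of the proofs

Proposition 5.1 and (F4) give the existence statement of Theorem A.

The stability condition of Theorem B also satisfies (a) and (b). Property (a) holds for its charge by the argument given for $Z_Uj^*$. For (b), $h_a(E)$ is at most the mass of $E|_{U_0}$, and we iterate (7).

Now suppose $\operatorname{Spec}R$ is smooth away from the origin. Then the twists of the residue field split-generate $D_{\rm sg}(R)$. By (F2) and (F4), $h_a(E)$ is the total dimension of $\operatorname{Hom}^*(G,E)$, and $\chi_a(E)=\pm\chi(G,E)$, where $G$ runs through these twists.

So (a) says that $Z$ is numerical. Property (b) gives the mass–Hom bound for a set of split generators, hence for every $G$. In particular, $|\chi(G,E)|\le C_G|Z(E)|$ for semistable $E$.

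The numerical Grothendieck group has finite rank, by Orlov's decompositions and Riemann–Roch. So finitely many functionals $\chi(G,-)$ define a norm on it, and the full support property follows. This last deduction is due to Cheng; see [ALT, §2]. Theorems A and B are proved. ∎
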